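\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{THM}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\newcommand{\vs}{\varsigma}
\numberwithin{equation}{section}

\title{The flecnodal curve and lines on sextic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth complex surface of degree six in $\mathbb P^3$ contains at most $180$ lines. This number is attained. The proof writes two intersection numbers on the flecnodal curve as sums of local indices, and estimates these indices with no genericity assumption on the surface.
\end{abstract}

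\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Flecnodes and lines}
A point of a smooth complex surface $X\subset\mathbb P^3$ is a flecnode if some line meets $X$ there with multiplicity at least four. When $X$ has degree $d\ge3$, the flecnodes are cut out by a form of degree $11d-24$, which vanishes on every line of $X$. Let $\ell(d)$ be the largest number of lines on such a surface. One gets Salmon's bound $\ell(d)\le d(11d-24)$. Falla Luza and Pereira \cite{FP} derive it from an extactic divisor of the web of asymptotic curves of $X$, and this web is also our starting point.

Segre \cite{Se} lowered the bound to $(d-2)(11d-6)$, and Bauer and Rams \cite{BR} to $11d^2-30d+18$. Only two exact values have been known: $\ell(3)=27$ and $\ell(4)=64$. The second was stated by Segre in 1943, and his proof was corrected by Rams and Sch\"utt \cite{RS1}; see also \cite{DIS}. For quintics one has $85\le\ell(5)\le127$ by \cite{YZ,RS2}. For sextics the known range is $180\le\ell(6)\le234$. The lower bound comes from the surface
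\begin{equation}\label{E:example}
x_0x_1(x_0^4-x_1^4)=x_2x_3(x_2^4-x_3^4)
\end{equation}
of Caporaso, Harris and Mazur \cite{CHM}, cf. \cite[Section 3]{BS}. We show that this example is optimal.

\begin{THM}\label{THM:main}
A smooth surface of degree six in $\mathbb P^3_{\mathbb C}$ contains at most $180$ lines. Hence $\ell(6)=180$.
\end{THM}

The closest earlier statement is due to Boissi\`ere and Sarti \cite{BS}. They obtain the bound $d(7d-12)$ for surfaces containing $d$ coplanar lines which satisfy a genericity condition. They also observe that it matches the best examples in degrees $4$, $6$, $8$ and $12$. We do not settle the last two degrees.

\subsection{Local indices}
We lift the flecnodal curve to the space of tangent directions and remove the lines. The residual curve $R$ meets each line in $12$ points, a count which goes back to Segre. We compare these points with the zeros of two sections on $R$. The first is the classical one detecting lines with five-fold contact. The second detects tangencies of $R$ with the \emph{other} direction of the asymptotic web. Either comparison gives $180$ if its section has isolated zeros. But both sections vanish on the multiple components of $R$, and for \eqref{E:example} these components account for the whole degree of $R$.

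In Sections \ref{S:flec} and \ref{S:indices} we use residue formulas to localize both counts on arbitrary components. Sections \ref{S:slow} to \ref{S:local} show that the local indices are non-negative, except at three kinds of points. In Section \ref{S:end} we see that the remaining points force $R$ to have too large a degree.

\section{The flecnodal curve}\label{S:flec}

\subsection{Equations}
From now on $X$ is a smooth sextic with $N$ lines. Its Gauss map is finite. So its plane sections are reduced, and its second fundamental form vanishes at finitely many points only.

Let $P\to X$ be the bundle of tangent directions, $T$ the tautological subbundle of the pull-back of $TX$, $\xi=c_1(T^*)$, and $H$ the hyperplane class. Since $K_X=2H$ and $c_2(X)=108$, we have $\xi H^2=6$, $\xi^2H=12$ and $\xi^3=-84$.

In affine coordinates write $X$ locally as $z=f(x,y)$. On $P$ we use coordinates $(x,y,p)$, where the direction is $\partial=\partial_x+p\,\partial_y$. Set
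\[
F_j=\partial^jf,\quad A_j=\partial^jf_y,\quad B_j=\partial^jf_{yy},\qquad A=A_1,\quad B=B_0,\quad C=f_{yyy}.
\]
A tangent line has contact at least $k$ when $F_2=\dots=F_{k-1}=0$, and on this locus $F_k$ is a section of $k\xi+6H$. The surface $Y=\{F_2=0\}$ is the asymptotic web. On it $A$ is a section of $K_X+6H=8H$, and $A^2=f_{xy}^2-f_{xx}f_{yy}$. Thus $A$ vanishes exactly over the parabolic points of $X$.

A general point of $X$ is not a flecnode \cite[Proposition 11.8]{EH}. So $Z=\{F_2=F_3=0\}$ is a curve of class $(2\xi+6H)(3\xi+6H)$, and $H\cdot Z=252$, $\xi\cdot Z=72$. We will also need
\[
W=3A_2^2-2AA_3+BF_4 .
\]

\subsection{Lines}
A line $L\subset X$ lifts to a component of $Z$, still denoted by $L$, with $\xi\cdot L=-2$. If $L=\{y=p=0\}$, then $W|_L$ is the Jacobian determinant of $(F_2,F_3)$ with respect to $(y,p)$. It equals $-2(A_0')^2$ times the Schwarzian derivative of $A_0|_L$. The latter function is the Gauss map on $L$, of degree five. Hence $L$ has multiplicity one in $Z$, and $W|_L$ has $16-4=12$ zeros. Where the Gauss map on $L$ has ramification index $r\ge2$, the order of $W|_L$ is $2r-4$.

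Let $R$ be the cycle $Z$ minus the $N$ lifted lines, and put
\[
M_0=4\xi+6H,\qquad M_1=2\xi+18H .
\]
Then $H\cdot R=252-N$ and
\begin{equation}\label{E:basic}
10(180-N)=M_0\cdot R-12N,\qquad 26(180-N)=M_1\cdot R-12N .
\end{equation}

\subsection{The other components}
Let $\Gamma$ be a component of $R$ which is not a fiber of $P\to X$. Denote by $m$ its multiplicity and by $k\in\{4,5,6\}$ the contact order at its general point. A \emph{branch} is a point of the normalization of such a component. With a dot for the derivative along $\Gamma$, set $a=\dot y-p\dot x$. Then
\begin{equation}\label{E:der}
\dot F_j=\dot xF_{j+1}+aA_j+j\dot pA_{j-1}.
\end{equation}
If $a\equiv0$ then $\dot pA\equiv0$, so either $\Gamma$ is a lifted line or the Gauss map is constant on it. Hence $a\not\equiv0$, and we put $\omega=\dot p/a$. Differentiating $F_2$, $A$ and $B$ gives
\begin{equation}\label{E:rel}
A_2=-2\omega A,\qquad \dot A=a(B_1+\omega B)-2\omega\dot xA,\qquad \dot B=\dot xB_1+aC .
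\end{equation}

We call $\Gamma$ \emph{parabolic} if $A\equiv0$ on it. Otherwise $Y$ is generically smooth along $\Gamma$ and $\partial$ is generically transverse to $\Gamma$, so $m=k-3$. In that case the other asymptotic direction is $\partial'=\partial_y-\frac{B}{2A}\partial$, and the image of $\Gamma$ in $X$ has tangent vector $a(h\,\partial+\partial')$, where
\[
h=\frac{\dot x}{a}+\frac{B}{2A}.
\]
We call $\Gamma$ \emph{asymptotic} if $h\equiv0$, and \emph{ordinary} otherwise. A component with $k=4$ which is not asymptotic is called \emph{regular}. By \eqref{E:der}, on a regular component $W=2AF_4h$ in the ordinary case and $W=BF_4$ in the parabolic case. Branches inherit these names. For each branch put
\[
g=\ord F_k,\quad c=\ord A,\quad b=\ord B,\quad \delta=\ord h,\quad \varrho=\Res(\omega\,dx).
\]

\begin{lemma}\label{L:degrees}
Summing over the branches of $\Gamma$ we have $\sum g=(k\xi+6H)\cdot\Gamma$, and
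\begin{align*}
&\textstyle\sum c=8H\cdot\Gamma, &&\textstyle\sum\delta=(2H-2\xi)\cdot\Gamma &&\text{if $\Gamma$ is ordinary;}\\
&\textstyle\sum c=8H\cdot\Gamma, &&\textstyle\sum\varrho=(4H-\xi)\cdot\Gamma &&\text{if $\Gamma$ is asymptotic;}\\
&\textstyle\sum b=(10H-2\xi)\cdot\Gamma, &&\textstyle\sum\varrho=-(H+\xi)\cdot\Gamma &&\text{if $\Gamma$ is parabolic.}
\end{align*}
The summands do not depend on the affine coordinates.
\end{lemma}

\begin{proof}
The function $h$ is a meromorphic section of $\mathrm{Hom}(TX/T,T)$. On a parabolic component, $B$ is a non-zero section of $(TX/T)^{-2}(6H)$. It remains to treat $\varrho$. Recall that the residues of a meromorphic connection on a line bundle add up to minus its degree.

An asymptotic component is a leaf of $\partial'$. As in the Camacho--Sad formula \cite{CS}, the bracket with $\partial'$, taken modulo $\partial'$, defines a connection on $T|_\Gamma$. Regard $p$ as a function of $(x,y)$ by means of $Y$. Along $\Gamma$ we have $p_y=\omega$ and $\partial p=0$. So in the frame $\partial$ the connection form takes the value $a(3\omega B+B_1)/2A$ on the tangent vector. By \eqref{E:rel} and $aB=-2\dot xA$, this form is $\frac12\,dA/A-\omega\,dx$. The second line follows.

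On a parabolic component consider the vectors $u=(1,x,y,z)$ and $u'=(0,1,p,F_1)$ of $\mathbb C^4$. They span a plane bundle $U$, and $\dot u'=\omega(\dot u-\dot xu')$. The kernel of differentiation $U\to(\mathbb C^4/U)\otimes\Omega^1_\Gamma$ is generically spanned by $v=u'-\omega u$, and $\dot v\equiv-\omega\dot xv$ modulo $u$. This defines a connection on $U/\langle u\rangle=T(-H)$ whose form is $-\omega\,dx$ in the frame $u'$. The third line follows.
\end{proof}

\section{Local indices}\label{S:indices}

\subsection{Definition}
We attach two numbers $\psi_0,\psi_1$ to each branch by the following table, replacing $\varrho$ by its real part. The last column is the pair of differences $M_i\cdot\Gamma-\sum\psi_i$, divided by $H\cdot\Gamma$, as given by Lemma \ref{L:degrees}.
\[
\begin{array}{l|c|c|c}
 &\psi_0&\psi_1&\\ \hline
\text{regular}&g&\ord W&(0,2)\\
\text{ordinary, }k=5&g+\delta/2&\psi_0+\delta+c&(-1,1)\\
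\text{ordinary, }k=6&g+\delta-c/4&\psi_0+\delta+c&(0,2)\\
\text{asymptotic}&g-(k-4)(c/2-\varrho)&\psi_0+c/2+2\varrho&(0,0)\\
\text{parabolic, }k\ge5&g+(k-4)\varrho&\psi_0+b&(k-4,k-2)
\end{array}
\]
For $o\in X$, let $m_o$ be the multiplicity in $R$ of the fiber over $o$, and let $\lambda_o=\sum_{L\ni o}\ord_o(W|_L)$. Summing over the branches above $o$, define
\[
I_0(o)=\sum m\psi_0+4m_o-\lambda_o,\qquad I_1(o)=\sum m\psi_1+2m_o-\lambda_o .
\]
Let $d_{\rm reg}$ be the sum of $mH\cdot\Gamma$ over the regular components, and $d_5$ the same sum over the ordinary components with $k=5$. Then \eqref{E:basic} gives
\begin{align}
10(180-N)&\ge\textstyle\sum_o I_0(o)-d_5,\label{E:first}\\
26(180-N)&\ge\textstyle\sum_o I_1(o)+2d_{\rm reg}+d_5.\label{E:second}
\end{align}

\begin{lemma}\label{L:nonpar}
If $o$ is not parabolic, then $I_0(o)\ge0$ and $I_1(o)\ge0$.
\end{lemma}

\begin{proof}
Here $c=\varrho=0$, and $x,y$ are coordinates on $Y$. Let $\iota$ be the intersection number in $Y$ of a branch with the lifted lines. If $y=0$ is a lifted line, then $F_3/y=-W/2A$ on it. Hence $\sum m\iota=\lambda_o$. If $\varphi=0$ is the branch, then $\ord\partial\varphi\ge\ord a$, so $g\ge\iota+m\ord a$. Since $\delta\ge-\ord a$, both $\psi_i$ are at least $\iota$.
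\end{proof}

\subsection{Roots}
Now let $o$ be parabolic. To study the branches through a point $q\in P$ above $o$, we take coordinates with $q=(0,0,0)$ and tangent plane $z=0$. Then $f$ is a unit times a reduced polynomial of degree at most six. If $y=0$ is a line of $X$, then $f$ contains $x^ry$, with $2\le r\le5$ as above. Otherwise $f$ contains some $x^i$ with $i\le6$.

Let $\phi$ be the lowest homogeneous part of $f$, of degree $\nu$. A \emph{root} is a Puiseux parametrization of a branch by a general linear coordinate. We normalize orders and residues by $\min(\ord x,\ord y)=1$, and write $|u|=2^{-\ord u}$. Roots are always counted with multiplicity $m$, so the sums defining $I_0$ and $I_1$ become sums over roots. The image of $Z$ in $X$ is defined by the resultant of $F_2$ and $F_3$. Therefore
\begin{equation}\label{E:count}
\#\{\text{roots}\}+\#\{\text{lines through }o\}\ge5\nu-12,\qquad m_o\ge(\nu-2)(\nu-3).
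\end{equation}

Give $x,y$ the weights $1,w$, with $w>1$ rational. Let $f_0$ be the initial form of $f$, and $n$ its weight. A \emph{$w$-root} is a root with $\ord y\ge w$ and $\ord p\ge w-1$. Its \emph{reduction} $(\alpha,\beta)$ is the value of $(y/x^w,p/x^{w-1})$ at the origin. The reduction solves the \emph{model system}, which is $F_2=F_3=0$ written for $f_0$ at $x=1$. A superscript $0$ denotes a value in the model; for instance $a^0=w\alpha-\beta$. An isolated solution of multiplicity $e$ is the reduction of exactly $e$ roots, where the line $y=0$ is counted if it lies in $X$. A regular $w$-root satisfies
\begin{equation}\label{E:reg}
\psi_0\ge\max(0,n-4),\qquad \psi_1\ge\max(0,2(n-w-2)),
\end{equation}
and every regular root satisfies these inequalities with $(w,n)=(1,\nu)$.

A root is \emph{slow} if $|px|<|y|$, and \emph{fast} otherwise. Slow roots have $\varrho=0$. A fast root is a $w$-root for $w=1+\ord p$, with $\beta\ne0$. We say that it is \emph{attached} to the corresponding $f_0$.

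\begin{thm}\label{T:local}
Every $o\in X$ has $I_0(o)\ge0$ and $I_1(o)\ge0$, unless it is of one of the following kinds.
\begin{enumerate}
\item \emph{Type $4$.} We have $I_0\ge-1$ and $I_1\ge4$. Some branch with $m=2$ and $c=3$ lies over a line of $X$.
\item \emph{Type $5$.} We have $I_0\ge-3$ and $I_1\ge5$. Some branch with $m=3$ and $c=4$ lies over a line $L$ with $r=5$. There are four regular branches, with images tangent to $L$, on each of which $f$ has order $7$.
\item \emph{Critical.} We have $I_0\ge12$, no line passes through $o$, and $n=6$ for $w=2$. There are six $2$-roots. One is asymptotic with $k=4$. The other five are regular, and $f$ does not vanish identically on any of them. The remaining roots contribute non-negatively to both indices.
\end{enumerate}
\end{thm}

The proof occupies the next three sections.

\section{Slow roots}\label{S:slow}

\subsection{Neighbors of a multiple root}
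Let $\gamma=(x,y,p)$ be a non-parabolic root with $k\ge5$ and $|\omega x|\le1$. Parametrize it by $t=y$ if it is slow and by $t=x$ otherwise. In this section we normalize $\ord t=1$. The \emph{neighborhood} of $\gamma$ consists of the Puiseux points $(x+s,\,y+ps,\,p+\epsilon)$ with
\begin{equation}\label{E:nbhd}
|s|,\ |\omega s|,\ |\epsilon|<1,\qquad |\epsilon|\max(|s|,|x|)<|at| .
\end{equation}
The Jacobian $J=a+\dot ps$ of $(s,t)\mapsto(x+s,y+ps)$ has the same leading term as $a$. So these points correspond bijectively, after a substitution $t\mapsto t(1+o(1))$, to Puiseux points parametrized by the same coordinate as $\gamma$. Put
\[
\rho=c-b,\qquad u=3\rho+b-\ord(at),
\]
and assume that $3\rho+b+4\varrho\ne0$ if $\rho>0$. For slow roots this is automatic.

\begin{lemma}\label{L:neighbors}
\begin{enumerate}
\item Suppose that another root with $k\ge5$ lies in the neighborhood of $\gamma$, at $(s,\epsilon)$. Then $\gamma$ has $k=5$, and $\ord\epsilon=\rho$, $\ord s\le g$, $u=g+2\ord s$.
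\item Let $\sigma=(u-g)/(k-3)$. Suppose that \eqref{E:nbhd} holds for $\ord s=\sigma$ and $\ord\epsilon=\rho$, and that $k=6$ or $\sigma>g$. Then the neighborhood contains $k-3$ regular roots with $\psi_0=u-\sigma$ and $\psi_1=\psi_0+b$. We call them the \emph{partners} of $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf F,\mathbf A,\mathbf B,\mathbf C$ be $F_2,A,B,C$ at $\epsilon=0$, seen as power series in $s$. Primes denote $\partial_s$. The operator $\mathcal D=\partial_t-\dot x\partial_s$ equals $J\partial_y+\dot p\,\partial_p$. Therefore
\begin{equation}\label{E:transport}
(J^2\mathbf A)'=J\mathcal D\mathbf F,\qquad (J\mathbf B)'=\mathcal D\mathbf A,\qquad J\mathbf C=\mathcal D\mathbf B .
\end{equation}
It follows that $Z$ is defined by $F_2=\mathbf F+2\epsilon\mathbf A+\epsilon^2\mathbf B$ and
\[
G=F_3+3\dot pF_2/J=\mathbf F'+J^{-1}\bigl(3\dot p\mathbf F+3\epsilon\mathcal D\mathbf F+3\epsilon^2\mathcal D\mathbf A+\epsilon^3\mathcal D\mathbf B\bigr).
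\]
Use Gauss norms on a closed polydisc whose radii $|s|,|\epsilon|$ satisfy \eqref{E:nbhd}. The operator $\epsilon J^{-1}\int_0^s\mathcal D$ has norm less than one. Let $E=\max(|\epsilon A|,|\epsilon^2B|)$. Integrating \eqref{E:transport} we get
\[
F_2\approx\mathbf F+2\epsilon A+\epsilon^2B,\qquad
G\approx\mathbf F'+\frac{3\epsilon^2}{a}(\dot A+2\omega\dot xA)+\frac{\epsilon^3}{a}(\dot B+\omega\dot xB),
\]
with errors smaller than $\max(\|\mathbf F\|,E)$ and $\max(\|\mathbf F'\|,E|\epsilon/at|)$ respectively. The equation of $X$ restricts to the tangent line as a combination of $s^5$ and $s^6$. Hence $\mathbf F'\approx F_5s^2/2+F_6s^3/6$.

Take a solution $(s,\epsilon)\ne(0,0)$ and the polydisc with its radii. If $E\le\|\mathbf F\|$, then $G\approx\mathbf F'$. Otherwise $\epsilon\approx-2A/B$ and $G\approx\mathbf F'+U$, where
\[
U=\frac{\epsilon^2A}{a}\Bigl(3\frac{\dot A}{A}-2\frac{\dot B}{B}+4\omega\dot x\Bigr).
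\]
The bracket has leading term $(3\rho+b+4\varrho)/t$, so $\ord U=u$.

At a solution we have $F_4=\partial G$, with $\partial=\partial_s+\epsilon J^{-1}(\mathcal D-\dot p\,\partial_\epsilon)$. The second summand has norm less than $1/|s|$. So $|F_4|=\|G\|/|s|$ whenever $s$ is a simple zero of the leading part of $G$. Non-zero roots of a binomial are simple. Thus $F_4=0$ forces $|F_5s^2|=|F_6s^3|=|U|$, which is (1).

In (2), the leading parts of $F_2$ and $G$ are $\epsilon(2A+\epsilon B)$ and $F_ks^{k-3}/(k-3)!+U$. Hensel's lemma gives $k-3$ solutions with $\ord F_4=u-\sigma$. At each of them $a,A,B$ have the same orders as on $\gamma$, and $|\dot x/a|<|B/A|$ by \eqref{E:nbhd}. So they are regular, with $\delta=-\rho$.
\end{proof}

\subsection{Flat roots}

\begin{lemma}\label{L:slow}
The slow roots with $k\ge5$ through $q$, together with some regular slow roots, satisfy $\sum\psi_0\ge0$ and $\psi_1=\psi_0+b$. There is at most one exception, which we call a \emph{flat} root. It has $b\ge c\ge1$ and
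\begin{equation}\label{E:flat}
\psi_0\ge g-(k-4)c/2,\qquad\psi_1\ge g-(k-5)c/2 .
\end{equation}
An ordinary flat root also has $\psi_0\ge-c/4$ and $\psi_1\ge3c/4$. If $y=0$ is a line of $X$, a flat root has $k=5$ and $g\ge1$.
\end{lemma}

\begin{proof}
Parabolic slow roots have $\psi_0=g$. Let $\gamma$ be non-parabolic, so that $\ord a=0$ and $u=3\rho+b-1$. In the situation of Lemma \ref{L:neighbors}(1) we have $\delta=-\rho$ and $\rho+\ord s>1$. Thus $4g\ge u+\ord s>2\rho$, and $\psi_0=g-\rho/2>0$.

Otherwise $\gamma$ is the only root with $k\ge5$ in its neighborhood. Its conjugates lie there, so $x$ and $p$ are power series in $y$. Then every slow root through $q$ lies in the neighborhood, and $\gamma$ is the only one with $k\ge5$. If $y=0$ is a line, then $F_r$ has order one on $\gamma$, whence $k=r=5$ and $g\ge1$. In particular $k=6$ implies $g=0$.

If $\rho\le0$ we call $\gamma$ flat. Then $\delta\ge0$ and the estimates follow from the table. Suppose $\rho\ge1$, so that $\delta=-\rho$ and $u\ge2\rho+b$. If $k=5$ and $g\ge\rho/2$ there is nothing to prove. If $k=5$ and $g<\rho/2$, then $u>3g$. There are two partners, and the total of $\psi_0$ is $(2g-\rho)+(u+g)>0$. If $k=6$ there are three partners, and the total is $2u-3(\rho+c/4)>0$.
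\end{proof}

Suppose that there is a flat root, or a slow root with partners. In the holomorphic coordinates $(s,t)$ we have
\begin{equation}\label{E:shape}
f=z(t)+s\,z_1(t)+s^kz_2(s,t).
\end{equation}
So no initial form $f_0$ at $q$ has a monomial of degree $2$, $3$ or $4$ in $x$.

For a flat root we may assume $x(t)=O(t^2)$, after a linear change. Differentiating $f_y$, $F_1$ and $f$ along it gives $\ord z_1=c+1$ and $\ord z\ge c+2$, with strict inequality if the root is asymptotic. Moreover $c\le4$. Indeed, otherwise the plane sextic would be the $6$-jet of a multiple of $s^5$, which is divisible by $x^2$. Consequently $\phi$ is the lowest homogeneous part of
\begin{equation}\label{E:cone}
y^{c+1}(\mu_0x+\mu_1y)+\mu_2x^5+x^5(\mu_3x+\mu_4y),\qquad\mu_0\ne0,
\end{equation}
where $\mu_2=\mu_4=0$ if $k=6$.

\section{Fast roots}\label{S:fast}

Initial forms are considered up to rescaling $x$, $y$ and $z$. Those with at least three monomials have
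\[
(w,n)=(2,4),\ (2,5),\ (3,6),\ (2,6),\ (2,7)\ \text{or}\ (3/2,6).
\]
We call such a form \emph{large} if $\deg_yf_0\ge3$. The \emph{cube} is $(y-x^2/2)^3$. Let $D_i$ be the Dickson polynomial, defined by $D_i(s+t,st)=s^i+t^i$.

\subsection{Multiple roots}

\begin{lemma}\label{L:multiple}
Let $\gamma$ be a fast root with $k\ge5$, attached to a form $f_0$ which is not the cube. Then $f_0$ has at least three monomials, $n\ge5$, $a^0\ne0$, and the following hold.
\begin{enumerate}
\item If $(w,n)=(3,6)$ then $\gamma$ is ordinary. If $(w,n)=(2,5)$ then $f_0=D_5$ and $\alpha=0$.
\item If $F_5^0=0$, then $\alpha=0$ and $f_0$ is $D_6$ or $yD_5$.
\item If $A^0=0$, then $\alpha=0$ and $f_0=y^3+x^2y^2+x^4y/6+x^6/135$. The roots with this reduction are not asymptotic, and on average they have $\psi_0\ge0$ and $\psi_1\ge2$.
\item If $A^0\ne0$ and $\gamma$ is ordinary, then $\psi_1\ge\psi_0+n-2w$, and
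\[
\psi_0\ge n-5-\tfrac{w-1}2\quad(k=5),\qquad \psi_0\ge n-5-w-\tfrac{n-w-1}4\quad(k=6).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $\beta=1$. Put $\sigma=1-\alpha$ and $S(x)=f_0(x,x-\sigma)$. Then $S''$ has a triple zero at $1$. The monomials of $f_0$ have distinct degrees, so $e=\deg f_0=\deg S$ is $5$ or $6$.

\emph{Monomials.} By Rolle's theorem the only possibility is $\alpha=0$ and $f_0=y^5$. Write $f=y^5+\tilde f$. The initial form of $\tilde f$ is $x^6$ or $x^5y$, so $|x\,\partial^3\tilde f|\le|\partial^2\tilde f|\ne0$ on $\gamma$. But $F_2=F_3=0$ gives $3p\,\partial^2\tilde f=y\,\partial^3\tilde f$. This contradicts $|y|<|px|$.

\emph{Binomials.} Here $\sigma\ne0$. Rescale to $\sigma=1$, which moves the triple zero to another non-zero point. Let $x^iy^j$ be the monomial of lower degree, and set
\[
Q(\zeta)=\zeta^{e-2}\,\bigl(x^i(x-1)^j\bigr)''\big|_{x=1/\zeta}.
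\]
This polynomial has only real zeros. If the other monomial is $x^e$, then $Q$ plus a non-zero constant has a triple zero, against Rolle's theorem.

If it is $x^ry$, then a non-horizontal inflectional tangent to the graph of $Q$ meets the axis at $(r+1)/(r-1)$. There is no such tangent for $y^2$. For $r=4$, the monomials $xy^2$, $x^2y^2$, $y^3$, $xy^3$, $y^4$ give the intercepts $\frac16,\frac43,\frac19,1,\frac89$. For $r=5$, the monomials $xy^2$, $x^3y^2$, $y^3$, $y^5$ give $\frac38,\frac{32}{27},\frac14,\frac34$, while each of $x^2y^2$, $xy^3$, $x^2y^3$, $y^4$, $xy^4$ gives two conjugate quadratic irrationals. So $\frac53$ and $\frac32$ do not occur.

The only other edge is $x^3y^2+\mu y^4$. For it $S''=20(x-x_0)^3$ is incompatible with $S''(1)=2$ and $S'''(1)=18$.

\emph{At least three monomials.} Suppose $a^0=0$. Applying \eqref{E:der} to the curve $y=\alpha x^w$ of the model gives $A^0=0$. So the gradient of $f_0$ is constant, hence zero, on this curve. Then $F_4^0=0$ shows that the curve is a triple factor, and $f_0$ is the cube.

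For $(w,n)=(3,6)$, the polynomial $S$ has no term in $x^5$, so it is $(x-1)^5(x+5)$ up to linear terms. This gives $f_0=x^6-15x^3y-45y^2$ and $\sigma=8/3$, where $a^0h^0=-1$. For $(2,5)$, comparison with $(x-1)^5$ gives $D_5$ and $\sigma=1$. In both cases $A^0F_5^0\ne0$. This proves (1).

If $F_5^0=0$, compare $S$ with $(x-1)^6$. For $(2,6)$ we get $(\sigma-1)^2(2\sigma-1)=0$, and $\sigma=1/2$ is the cube. For $(2,7)$ we get $(\sigma-1)^2(\sigma-4)=0$, and the coefficient of $x^2$ excludes $\sigma=4$. For $(3/2,6)$ we get the incompatible equations $21\sigma^2-30\sigma+10=0=24\sigma^3-30\sigma^2+5$. This proves (2).

If $A^0=0$, then $A_2^0=A_3^0=0$ by \eqref{E:der}. So the Hessian $F_2B-A^2$ of $f_0$ has a triple zero at $(1,\alpha)$. For $x^6+\mu x^3y^2+\mu'y^4$, the Hessian at $x=1$ is a quadratic polynomial in $y^2$ with non-zero constant term, so this is impossible. For $x^5y+\mu x^3y^2+\mu'xy^3$ it is
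\[
-\bigl(25+20\mu y+(24\mu^2-90\mu')y^2+9\mu'^2y^4\bigr).
\]
After rescaling, it would be proportional to $(y-1)^3(y+3)$. Then $\mu'$ would be real and $9\mu'^2=-25/3$. For $(2,6)$, the polynomial $\partial_yf_0(x,x-\sigma)$ is a constant plus a multiple of $(x-1)^4$. This gives $\sigma=1/2$, the cube, or $\sigma=1$ and the form in (3).

For that form $g=1$, $b=2$, $\varrho=-1$, $\ord a=1$ and $\rho>1$. Since $a^0B^0\ne0$, no root with this reduction is asymptotic. If $\gamma$ is parabolic, then $(\psi_0,\psi_1)=(0,2)$. Otherwise Lemma \ref{L:neighbors} applies with $u=3\rho>3g$. Then $\gamma$ is the only root with $k\ge5$ having this reduction, and it has two partners. Their total of $\psi_0$ is $(2-\rho)+(3\rho+1)>0$, and $\psi_1=\psi_0+2$ for each. This proves (3).

Finally, (4) follows from $g\ge n-k$, $c=n-w-1$ and $\delta\ge1-w$.
\end{proof}

\subsection{Asymptotic roots}

\begin{lemma}\label{L:asym}
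Let $\gamma$ be an asymptotic $w$-root with $(\alpha,\beta)\ne(0,0)$, and assume that $f_0$ is not the cube. Put $\vs=\varrho+w-1$. Then $\deg_yf_0\ge2$, and $\vs=0$ if and only if $\alpha=0$. If $\alpha\ne0$ or $y^3\nmid f_0$, we can rescale so that $a^0=1$, $\alpha=\vs/(w(w-1))$, and at the point $(1,\alpha)$
\begin{equation}\label{E:normal}
f_0=\frac{\vs\,\partial_yf_0}{n(n-1)},\quad \partial_yf_0=\frac1{n-w},\quad \partial_y^2f_0=2,\quad \partial_y^3f_0=3n-9w+3+4\vs .
\end{equation}
If $f_0$ has at most two monomials, then $\vs\ge0$. If $k=4$, then $\psi_0\ge n-4$ and
\begin{equation}\label{E:asym}
\psi_1\ge\tfrac32n-\tfrac52(w+1)+2\re\vs,\qquad\text{and}\quad\psi_1\ge2w-4\ \text{ if }\deg_yf_0=2 .
\end{equation}
\end{lemma}

\begin{proof}
With $x$ as parameter, $h=0$ and \eqref{E:rel} give
\[
aB=-2A,\qquad \frac{d}{dx}f_y=-A,\qquad \ddot z=f_y\ddot y,\qquad \frac{aC}{B}=\frac{\dot B}{B}+\frac{\dot A}{2A}+2\omega .
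\]
If $B^0=0$, then all second derivatives of $f_0$ vanish at $(1,\alpha)$. So $f_0$ has a triple factor there, and $\alpha=0$. If $B^0\ne0$, the last identity gives $|\omega x|\le1$. In both cases $a^0\ne0$. Since $\omega=(\ddot y-\dot a)/a$, we get $\vs=w(w-1)\alpha/a^0$. The leading terms of the four identities give \eqref{E:normal}. The table gives \eqref{E:asym}; if $\deg_yf_0=2$ we use $c/2+2\varrho=-b$.

If $\alpha\ne0$, then $y\partial_yf_0=\kappa f_0$ at $(1,\alpha)$, where $\kappa=n(n-1)/(w(w-1))>\deg_yf_0$. This excludes monomials. For a binomial with degrees $j_1<j_2$ in $y$ it yields
\[
\frac{2(n-w)\vs}{w(w-1)}=\frac{y\,\partial_y^2f_0}{\partial_yf_0}=j_1+j_2-1-\frac{j_1j_2}{\kappa}>0 .\qedhere
\]
\end{proof}

For the three pairs $(w,n)$ below, \eqref{E:normal} determines $f_0$ and the reduction from $\vs$. Imposing $y\mid f_0$ in the second case and evenness in $y$ in the third, we find
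\begin{equation}\label{E:three}
\begin{array}{lll}
(2,6):&\vs\text{ arbitrary},&F_4^0=3\vs(5-6\vs);\\
(2,7):&\vs(14\vs^3+21\vs^2-42\vs+16)=0,&F_4^0=-18\vs^2;\\
(\frac32,6):&32\vs^3+60\vs^2-36\vs+3=0,&8\vs F_4^0=45-40\vs-140\vs^2-144\vs^3 .
\end{array}
\end{equation}
Both cubics in the middle column are irreducible over $\mathbb Q$. The value $\vs=0$ corresponds to $yD_4$ in the first row and to $yD_5$ in the second.

\subsection{Forms which are not large}

\begin{prop}\label{P:small}
\begin{enumerate}
\item Discard the flat roots and the fast roots attached to forms with at least three monomials. On average, the remaining roots have $\psi_0\ge0$ and $\psi_1\ge\max(0,\frac32\nu-5)$. Each fast root among them satisfies these bounds individually.
\item The fast roots attached to a trinomial with $\deg_yf_0=2$ have $\sum\psi_0\ge0$ and $\sum\psi_1\ge0$.
\item Let $r\ge3$ and let $f_0$ be $x^ry+y^2$, $x^ry+xy^2$, $x^ry+y^3$, or $x^5y+x^2y^2$ with $r=5$. The fast roots attached to $f_0$ have $\sum\psi_i\ge2r-4$ for $i=0,1$.
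\end{enumerate}
\end{prop}

\begin{proof}
(1) For regular roots use \eqref{E:reg}. For slow roots use Lemma \ref{L:slow} and $b\ge\nu-2$ when $k\ge5$, and $\psi_1=g+c/2$ when the root is asymptotic with $k=4$. By Lemma \ref{L:multiple} only fast asymptotic roots with $k=4$ remain. With $j=\deg_yf_0\ge2$ we have $n\ge\nu+j(w-1)$, so
\[
\psi_1\ge\tfrac32\nu-5+\tfrac12(3j-5)(w-1)+2\vs .
\]
This suffices for $\nu\ge4$. For $\nu\le3$ the form $f_0$ is a binomial. If $j=3$, then $w\ge4/3$ and the bound is positive. If $j=2$, then either $w\ge2$ and $\psi_1\ge2w-4$, or $f_0=x^4+xy^2$ and $2\vs=3/10$ makes the bound positive.

(2) Here $w\ge2$, so roots with $k=4$ have $\psi_i\ge0$. The other roots are ordinary with $k=5$, by Lemma \ref{L:multiple}, \eqref{E:normal} and \eqref{E:three}. (For $(w,n)=(2,6)$, an asymptotic root has $\vs=-3/4$.) They have $\psi_i\ge0$, except that for $D_5$ we only get $\psi_0\ge-1/2$. The model system of $D_5$ has the double solution $(0,1)$ and the simple solution $(0,2)$. The latter gives $\psi_0\ge1$.

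(3) In the four cases the model system has $1$, $2$, $4$, $3$ solutions with $\beta\ne0$. All the corresponding roots have $k=4$, and $\psi_0$ is at least $2r-4$, $2r-5$, $\frac32r-4$, $4$ respectively. If one of them is regular, it has $\psi_1\ge2r-4$. Otherwise \eqref{E:asym} bounds each $\psi_1$ below by $2r-4$, $2r-6$, $r-\frac52$, $2$. This suffices except for $x^3y+xy^2$. There \eqref{E:normal} forces $\alpha=0$ for an asymptotic root, so the solution $(2,-1)$ gives a regular one.
\end{proof}

\section{Estimates for the local indices}\label{S:local}

We now prove Theorem \ref{T:local} at a parabolic point. We use \eqref{E:count} and Proposition \ref{P:small} throughout. A line along a simple factor of $\phi$ has $r=\nu-1$. Inequalities between pairs refer to $(\psi_0,\psi_1)$ or $(I_0,I_1)$.

\subsection{Points with no large form}

\emph{Case $\nu\le3$.} At most one line has $r\ge3$, and Proposition \ref{P:small}(3) compensates for it. By \eqref{E:cone}, a flat root needs $\nu=3$ and $c=1$, and is unique. It can contribute negatively only if $g=0$. It then contributes at least $(-1,0)$ for $k=5$ and $(-3,-\frac32)$ for $k=6$. By \eqref{E:shape}, $x^k+xy^2$ is an initial form. Two fast roots are attached to it, each contributing at least $(k-4,k-5)$.

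\emph{Case $\nu=4$.} Here $m_o\ge2$. A line along a factor of $\phi$ of multiplicity $j$ has $2r-4\le2j$, unless $j=2$ and $r=5$. Lines of the latter sort are compensated by Proposition \ref{P:small}(3). A flat root has $c=2$, and its direction is a triple factor of $\phi$.

Suppose first that some multiple factor of $\phi$ is not a line of $X$, or is a compensated line. The other lines cost at most $4$, which settles the matter if there is no flat root. If there is one, then $\lambda_o\le2$, the flat root contributes at least $(-6,-3)$, and there are at least four other roots with average at least $(0,1)$.

In the remaining case there are no trinomials, and a flat root has $k=5$, $g\ge1$. So there are at least four roots, with average at least $(0,1)$, while $\lambda_o\le8$.

\emph{Case $\nu=5$.} Here $m_o\ge6$ and $\lambda_o\le20$. There are at least eight roots and no trinomials. Without flat roots we are done. Suppose that a flat root has $c=3$. By \eqref{E:cone}, $\partial_x$ is the only direction $v$ such that $\partial_v^2\phi$ is a cube or zero. So this flat root is the only one. If it has $k=5$, then
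\[
(I_0,I_1)\ge(24-20-3,\ 12-20+6\cdot\tfrac52).
\]
If it has $k=6$, then $\lambda_o\le4$, and it contributes at least $(-9,-\frac92)$.

If a flat root has $c=4$, then $\phi=x^5$, $k=5$ and $\lambda_o\le6$. Along every flat root $x=O(y^2)$, so the second fundamental form divided by $y^4$ has the same non-zero limit. Hence there are at most two flat branches, each contributing at least $(-4,0)$.

\emph{Case $\nu=6$.} The plane section consists of six distinct lines, so $\lambda_o=36$ and $m_o\ge12$. The surface $z=\phi$ is not ruled. So the first inequality in \eqref{E:count} is an equality, and there are twelve roots. By \eqref{E:cone}, a flat root has $c=4$, and $g\ge1$ if $k=5$. Thus the roots have average at least $(-1,1)$, which is what we need, unless some flat root is asymptotic with $k=6$.

In that case $\phi=xy^5+x^6$. The only quartic operator of the form $\partial_v^2\partial_{v'}^2$ killing $\phi$ is $\partial_x^2\partial_y^2$. It follows from \eqref{E:cone} that there is no other flat root. Hence
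\[
(I_0,I_1)\ge(48-36-12,\ 24-36-6+9\cdot4).
\]

\subsection{Large forms with $\nu=4$}
A point has at most one large form. When it has one, \eqref{E:shape} and \eqref{E:cone} show that there are no flat roots and no partners of slow roots. So every root which is not a $w$-root for that form has $\psi_i\ge0$.

Let $(w,n)=(3/2,6)$. Then $\phi=y^4$, $\lambda_o=0$ and $m_o\ge2$. By \eqref{E:three}, asymptotic fast roots have $k=4$, and so $\psi_1\ge\frac{11}4+2\vs$. The cubic for $\vs$ has two positive zeros and one in $(-\frac{19}8,0)$. The last one accounts for at most two conjugate roots, each with $\psi_1>-2$. All other values are non-negative by Lemma \ref{L:multiple}. So both indices are non-negative.

Let $(w,n)=(2,7)$. Then $\lambda_o\le8$ and $m_o\ge2$. In $\mathbb P(1,2,1)$ the equations $F_2,F_3$ for $f_0$ have intersection number $10$, of which $2$ lies at $x=0$. So there are seven $2$-roots besides the line. Those with $\beta=0$ have $F_4^0\ne0$.

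If $f_0\ne yD_5$, all seven have $\psi_0\ge0$. They also have $\psi_1\ge3$, except for at most one with $\psi_1>-3$. Indeed, asymptotic ones have $k=4$ and $\psi_1\ge3+2\re\vs$, and the cubic in \eqref{E:three} has one zero in $(-3,-2)$ and two with positive real part. So both indices are non-negative.

For $yD_5=x^5y-5x^3y^2+5xy^3$, the non-zero solutions are $(0,1)$, which is triple, and four simple ones. For these, $\beta-1$ is a zero of $18t^4+18t^3-3t^2-15t-4$. Two of the values of $\alpha$ are non-real and the others are near $0.60$ and $-0.99$, so $f_0(1,\alpha)\ne0$. They give regular roots. Otherwise the three conjugates of $\vs$ would give three non-zero solutions of $y\partial_yf_0=21f_0$, which has two. So these four roots contribute at least $(12,24)$.

The other three contribute at least $(-3,-2)$, unless they form one asymptotic root with $k=6$. That root has $c=4$ and $\varrho=-1$, and contributes at least $(-15,-15)$. Since $\ord y>2$, the identity $\ddot z=f_y\ddot y$ forces $y\equiv0$ on it. This is a point of type $5$.

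\subsection{The cube}
It remains to treat large forms with $(w,n)=(2,6)$. Here $\phi=y^3$.

Suppose first that $f_0$ is the cube. Let $y=y_0(x)$ be the curve $f_{yy}=0$. Put $\eta=y-y_0$ and $v=p-y_0'$. Then $f=\eta^3(1+o(1))+\mu_1(x)\eta+\mu_0(x)$. The number
\[
e=\min\bigl(\tfrac13\ord\mu_1',\ \tfrac14\ord(\mu_0''-\mu_1y_0'')\bigr)
\]
exceeds $1$. It is finite because the second fundamental form has isolated zeros. Rescale $v$ by $x^e$ and $\eta$ by $x^{2e}$. To leading order $\partial$ becomes $v\partial_\eta-\partial_v$, and for some $(e_2,e_3)\ne(0,0)$ we get
\[
F_2=6\eta v^2-3\eta^2+e_2v+e_3,\quad F_3=6v^3-18\eta v-e_2,\quad F_4=18(\eta-2v^2),\quad F_5=90v .
\]
The six solutions of $F_2=F_3=0$ account for all the $2$-roots. On them the leading part of $W$ is $108(2v^2-\eta)(v^2-2\eta)$.

A root with $k\ge5$ has $\eta=2v^2\ne0$, which gives $e_3^3/e_2^4=1/30$. It is ordinary with $k=5$, $g=e$, $c=3e$ and $\delta=-e$, so $\psi_i>0$. An asymptotic root has $v^2=2\eta\ne0$, which gives $e_3^3/e_2^4=1/192$ and $v=-4e_3/e_2$. So if there is an asymptotic root, it is unique and the other five are regular. On all of them $\ord f=\ord\mu_0=3e+3$. The point is then critical. Otherwise both indices are non-negative.

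\subsection{The other large forms with $\nu=3$}
The model system has six solutions, or five if $x^2y^2$ is absent from $f_0$. If $x^6$ is absent, one of the six is a line and $\lambda_o=4$. Otherwise $\lambda_o=0$. Non-zero solutions with $\beta=0$ have $F_4^0\ne0$. Sections \ref{S:indices} and \ref{S:fast} give these lower bounds for the $2$-roots:
\[
\begin{array}{ll@{\qquad}ll}
\text{regular}&(2,4)&\text{asymptotic, }k=4&(2,\frac32+2\re\vs)\\
\text{ordinary, }k=5&(\frac12,\frac52)&\text{asymptotic, }k=5,\ \vs=\frac56&(-\frac23,\frac12)\\
\text{ordinary, }k=6&(-\frac74,\frac14)&\text{asymptotic, }k=5,\ \vs=0&(-\frac32,-2).
\end{array}
\]
The exception is the reduction in Lemma \ref{L:multiple}(3), where the average is at least $(0,2)$.

Write $f_0=\eta^3+e_2x^4\eta+\frac1{30}(e_3+e_1e_2)x^6$, with $\eta=y-e_1x^2/2$. Up to rescaling, $f_0$ is the point $(e_1:e_2:e_3)$ of $\mathbb P(1,2,3)$. For the normal form \eqref{E:normal}, with $\zeta=4\vs-5$, this point is
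\begin{equation}\label{E:moduli}
\bigl(\tfrac14(\zeta^2+13\zeta+24):\ \tfrac32\zeta:\ 3(\zeta^2-15\zeta-40)\bigr).
\end{equation}
Suppose that $\zeta$ and $\zeta'=\theta^2\zeta$ give the same point through a scaling $\theta\ne1$. With $u=\theta\zeta$ we find
\[
\zeta+\zeta'=24/u-u-13,\qquad u^4+15u^3-520u+960=0 .
\]
The quartic is irreducible, so $\zeta$ is irrational. Its zeros are approximately $2.20$, $3.75$ and $-10.48\pm2.58i$, so $\re(24/u-u)>0$. Therefore two asymptotic roots with distinct reductions have $k=4$, and their values of $\psi_1$ have positive sum. There are at most three asymptotic roots, since their reductions satisfy $y\partial_yf_0=15f_0$.

\emph{Roots with $\psi_0<0$.} If $k=6$ then $f_0=D_6$. Its other three solutions are simple, with $(\beta-2)(\beta^2-11\beta+14)=0$, so $I_0\ge6-\frac{21}4$.

For $\vs=\frac56$, the form contains $x^6$ and differs from $D_6$ and from the form in Lemma \ref{L:multiple}(3). So $I_0\ge2-\frac43$ and $I_1\ge0$.

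For $\vs=0$ we have $f_0=yD_4$. Besides the line and the double solution there are three simple ones, with $\beta^3-5\beta^2+3\beta-1=0$. They give regular roots because $\zeta$ is rational. Hence $(I_0,I_1)\ge(6-3-4,\,12-4-4)$. As before $y\equiv0$ on the multiple root, and the point is of type $4$.

In all other cases $I_0\ge0$. If there is a line, note that one of the five roots has $k=4$.

\emph{The index $I_1$.} We may now assume that all asymptotic roots have $k=4$. If their number is not one, the preceding bounds give $I_1\ge0$. So let there be exactly one, with parameter $\vs$. The other roots contribute at least $6+\lambda_o$. Hence $I_1\ge0$ if $\re\vs\ge-15/4$.

Assume $\re\vs<-15/4$ and normalize $e_1=1$. With $v=p-1$, the model has
\begin{align*}
F_2&=6\eta v^2-3\eta^2+e_2(12\eta+8v)+e_3,\\
F_3&=6v^3-18\eta v+e_2(24\eta+36v-8)+4e_3,\\
F_4&=18\eta-36v^2+e_2(24\eta+96v-60)+12e_3 .
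\end{align*}
In the rest of this section $|\cdot|$ is the usual absolute value on $\mathbb C$. As polynomials in $\vs$, the entries of \eqref{E:moduli} have only real zeros, all greater than $-3/2$. For two such zeros $t,t'$, the quotient $|\vs-t|/|\vs-t'|$ on a half-plane $\re\vs\le\vs_0<-3/2$ is at most the larger of $1$ and its value at $\vs_0$. This gives $|e_2|<0.018$ and $|e_3|<0.029$.

At $\eta=-\frac12$, the equation $F_2=0$ then forces $0.4<|v|<0.6$, whence $|F_3|>1$. So no solution has $\alpha=0$. In particular there is no line, and the forms in Lemma \ref{L:multiple}(2) and (3) do not occur.

Eliminating $e_2,e_3$ from $F_2=F_3=F_4=0$ gives
\[
(1+2\eta)\bigl(3v^3+(4v^2-2\eta)(1-2\eta)-14\eta v\bigr)=0 .
\]
Away from the origin, the second factor is parametrized by
\[
\eta=\frac{1+4\tau}{2\tau^2(\tau+4)},\quad v=\frac{1-\tau}{\tau(\tau+4)},\quad\text{with}\quad
e_2=\frac{15}{4\tau(\tau+4)^2},\quad \frac{e_3}{e_2}=\frac{8\tau^2-12\tau-1}{\tau^2(\tau+4)} .
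\]
Suppose that two parameters $\tau$ and $\theta^2\tau$ give the same form. The same elimination as above, with $u=\theta\tau$, gives $2u^3+3u^2=1$ and $e_2=15/(4u^2(u-4))$. So $e_2$ is $-3/4$ or $-30/7$, which is excluded. Thus at most one solution has $F_4^0=0$. The five non-asymptotic roots then contribute at least $17$, and $I_1\ge0$ if $\re\vs\ge-37/4$.

Finally assume $\re\vs<-37/4$. Now \eqref{E:moduli} gives
\[
0<|e_2|<0.000655,\qquad |e_3/e_2|<0.362,\qquad |e_3^3/e_2^4|<77 .
\]
A solution with $F_4^0=0$ would have $|\tau|>15$, and then $|e_3^3/e_2^4|>78$. So the five roots are regular.

Put $\varepsilon=|e_2|^{1/3}<0.087$, $v=\varepsilon V$ and $\eta=\varepsilon^2\Theta$. At a solution,
\begin{align*}
3|\Theta|\,|2V^2-\Theta|&\le1.05|\Theta|+8|V|+4.3,\\
6|V|\,|V^2-3\Theta|&\le0.2|\Theta|+3.2|V|+9.5 .
\end{align*}
Suppose $|\Theta|\ge2$. The first inequality gives $|2V^2-\Theta|\le1.07+1.34|V|$, so $|V|\ge0.42$. The second gives $32.8|V|\le6|V|^3+9.9$, so $|V|>2$. Then the first gives $|\Theta|\ge|V|^2$, which contradicts the second. Therefore $|\eta|<2\varepsilon^2$, and
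\[
|f_0(1,\alpha)/e_2|\ge\frac{1-0.362}{30}-2\varepsilon^2-8\varepsilon^3>0 .
\]
The point is critical. This completes the proof of Theorem \ref{T:local}.\qed

\section{Lines on sextic surfaces}\label{S:end}

\subsection{Asymptotic components}
At a critical point we have no control on the residue $\varrho$. We replace it by a cruder global estimate. Let $d_{\rm as}$ be the total degree of the asymptotic components with $k=4$ which do not lie over lines. Let $n_4$ and $n_5$ be the numbers of points of types $4$ and $5$.

\begin{lemma}\label{L:crude}
If $X$ has a critical point, then
\[
26(180-N)\ge26+4n_4+5n_5+2d_{\rm reg}+d_5-\tfrac{20}3d_{\rm as}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be a component counted in $d_{\rm as}$. The third differential of $f$, evaluated on the asymptotic vector $B\partial-2A\partial_y$, is $-2AQ$, where
\[
Q=3A_2B^2-6ABB_1+4A^2C .
\]
So $Q$ is a section of $28H-3\xi$ on $\Gamma$. It is not identically zero. Otherwise the tangent lift of the image of $\Gamma$ would be a component of $Z$ with $a\equiv0$, that is, a line.

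On these components, redefine $\psi_1=g+\frac23\ord Q$. Then $M_1\cdot\Gamma-\sum\psi_1=-\frac{20}3H\cdot\Gamma$. So \eqref{E:second} holds for the new indices, with the extra term $-\frac{20}3d_{\rm as}$.

The new $\psi_1$ is at least $g$, so Lemma \ref{L:nonpar} is unaffected. On a $w$-root it is at least $n-4+\frac23(3n-5w-2)$. Hence \eqref{E:reg} holds whenever $n\ge\frac43(w+1)$, and this covers every case in which we used a positive bound from \eqref{E:reg}. Thus the estimates of Sections \ref{S:fast} and \ref{S:local} remain valid when these roots are treated as regular. At a critical point they now give $I_1\ge5\cdot4+6=26$.
\end{proof}

\subsection{The bound}

\begin{thm}[Theorem \ref{THM:main} of the introduction]
A smooth sextic $X\subset\mathbb P^3_{\mathbb C}$ contains at most $180$ lines.
\end{thm}

\begin{proof}
If there is no critical point, this follows from \eqref{E:second} and Theorem \ref{T:local}. Suppose that there is one and that $N\ge181$. Then \eqref{E:first} gives
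\begin{equation}\label{E:22}
d_5+n_4+3n_5\ge22 .
\end{equation}
The five regular roots at a critical point lie on components not contained in the tangent plane, and each meets that plane with order at least six. So $d_{\rm reg}\ge30$.

Let $d_{\rm ex}$ be the sum of $mH\cdot\Gamma$ over the components carrying the multiple branches of points of types $4$ and $5$. Since $\sum c=8H\cdot\Gamma$ and these components have $H\cdot\Gamma=1$, each carries at most two such points. Thus $d_{\rm ex}\ge n_4+\frac32n_5$. Moreover
\[
d_{\rm as}+d_{\rm reg}+d_5+d_{\rm ex}\le H\cdot R\le71 .
\]
Substituting in Lemma \ref{L:crude} we obtain
\begin{equation}\label{E:last}
26d_{\rm reg}+23d_5+20d_{\rm ex}+12n_4+15n_5\le1264 .
\end{equation}

Suppose that no component carries two points of type $5$. Then $d_{\rm ex}\ge n_4+3n_5$. By \eqref{E:22}, the left side of \eqref{E:last} is at least $26\cdot30+23\cdot22=1286$, a contradiction.

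So some line $L$ serves two points $o,o'$ of type $5$. Since $r=5$ at $o$, the tangent plane at $o$ cuts $X$ near $o'$ in $L$ alone. The regular components not contained in this plane meet it with multiplicity at least $4\cdot7$ at $o$ and $4\cdot2$ at $o'$. Hence $d_{\rm reg}\ge36$. The left side of \eqref{E:last} is now at least $26\cdot36+15\cdot22=1266$, again a contradiction.
\end{proof}

\begin{remark}
The Fermat sextic illustrates the count. It has $108$ lines, $36$ points with $(I_0,I_1)=(12,36)$, and four parabolic components of degree six with $k=m=6$. The identities \eqref{E:basic} read $720=432+288$ and $1872=1296+576$.
\end{remark}

\begin{remark}
In degree $d$, take $M_0=4\xi+dH$ and $M_1=2\xi+(4d-6)H$. The left sides of \eqref{E:basic} become $5(d-4)$ and $8d-22$ times $d(7d-12)-N$. Our local estimates use $d=6$ in an essential way, and we do not know whether $\ell(8)=352$ and $\ell(12)=864$.
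\end{remark}

\end{document}
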